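# The J-equation without stability: the Datar–Mete–Song conjecture, partial regularity, and convergence of the J-flow

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X$ be a connected compact Kähler manifold of dimension $n\ge2$, let $\alpha,\beta$ be Kähler classes, and fix a Kähler form $\omega\in\beta$. Write $dd^c=i\partial\bar\partial$, $\theta_u=\theta+dd^cu$ and $dV=\omega^n/\beta^n$. For an irreducible subvariety $V$ of dimension $q\ge 1$, put
$$\mu_V=q\,\frac{\alpha^{q-1}\cdot\beta\cdot V}{\alpha^q\cdot V},\qquad \mu=\mu_X .$$
The pair $(\alpha,\beta)$ is *semistable* if $\mu_V\le\mu$ for all $V$. In that case $\operatorname{Dest}^{opt}(\alpha,\beta)$ is the union of the proper subvarieties with $\mu_V=\mu$. The *minimal slope* is
$$\zeta_{\min}=\inf\ n\,\frac{L^{n-1}\cdot\pi^*\beta}{L^n}\le\mu .$$
The infimum runs over Kähler modifications $\pi:Y\to X$ and big and nef classes $L=\pi^*\alpha-[D]$, with $D$ an effective $\mathbb R$-divisor.

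The J-equation is $\operatorname{tr}_\chi\omega=\mu$ for a Kähler form $\chi\in\alpha$, and the J-flow is $\partial_t\chi=-dd^c\operatorname{tr}_\chi\omega$. Datar, Mete and Song [DMS] conjectured that, for **every** pair, there is a unique Kähler current $T\in\alpha$ with
$$n\langle T^{n-1}\rangle\wedge\omega=\zeta_{\min}\langle T^n\rangle, \tag{1}$$
where $\langle\cdot\rangle$ is the non-pluripolar product. They also expected $T$ to be the limit of the J-flow.

### Previous results

* **Stable pairs.** The J-equation is solvable exactly when $\mu_V<\mu$ for all proper $V$ (G. Chen [Ch], Datar–Pingali, Song [So], after Lejmi–Székelyhidi and Collins–Székelyhidi). The flow then converges smoothly (Song–Weinkove [SW]).
* **Semistable pairs.** Murakami constructed weak solutions. Fu [Fu] proved that semistability is equivalent to $\zeta_{\min}=\mu$. Partial regularity is known on surfaces (Fang–Lai–Song–Weinkove) and on the open orbit for toric data [Fu]. Khalid and Sjöström Dyrefelt asked whether $\operatorname{Dest}^{opt}$ is analytic. This is known in low dimension or under extra hypotheses (Sjöström Dyrefelt and collaborators), and for toric manifolds [Fu].
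* **Unstable pairs.** There are results for surfaces and for examples with Calabi symmetry (Fang–Lai, [DMS], Murakami). The general case is recorded as open in [Fu].

This account rests on [Fu] and on my recollection. I could not search for later preprints.

### New results

**Theorem A.** *For arbitrary Kähler classes $\alpha,\beta$ and any Kähler form $\omega\in\beta$:*

1. *There is exactly one Kähler current $T\in\alpha$ satisfying (1).*
2. *There is a proper analytic subset $Z\subset X$, depending only on $(\alpha,\omega)$, outside which $T$ is a smooth Kähler metric.*
3. *From every initial Kähler metric in $\alpha$, the J-flow converges to $T$, weakly on $X$ and in $C^\infty_{\rm loc}(X\setminus Z)$.*
4. *With $\chi$ ranging over Kähler forms in $\alpha$, and $S$ over closed positive currents in $\alpha$ with absolutely continuous part $S_{ac}$,*
$$\zeta_{\min}=\sup_\chi\ \min_X\operatorname{tr}_\chi\omega=\min_S\ \operatorname*{ess\,sup}_X\operatorname{tr}_{S_{ac}}\omega .$$

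**Theorem B.** *The pair is semistable if and only if all Lelong numbers of $T$ vanish. In that case the set $Z$ constructed in §7 satisfies*
$$\operatorname{Dest}^{opt}(\alpha,\beta)=\operatorname{sing\,supp}T=Z .$$
*In particular $\operatorname{Dest}^{opt}(\alpha,\beta)$ is analytic, and $T$ is smooth exactly on its complement.*

Theorem A proves the conjecture in all dimensions and adds regularity and convergence. Theorem B answers the analyticity and regularity questions left open in [Fu].

The proof has three main new steps. A Li–Yau type estimate shows that the flow selects a constant (§4). Bergman approximation preserves the inequality $\operatorname{tr}_S\omega\le c$, which identifies this constant (§6). A minimax argument produces a strict singular barrier with no stability assumption (§7).

Several ideas are borrowed. The envelope argument in §5 extends Fu's, and the gluing in §6 is Demailly's. Section 7 is inspired by mass concentration ([DP], [Ch]) and by Chiose's dual version of it. Section 8 adapts estimates of Błocki, Székelyhidi [Sz] and Song–Weinkove. Section 9 follows the strategy of Collins–Tosatti [CT].

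## 2. Quoted results

**(R1) Products** (Bedford–Taylor, [BEGZ]). Products of currents with locally bounded potentials are continuous along decreasing sequences of potentials, also after wedging with a current of integration. Non-pluripolar products are multilinear, local in the plurifine topology, and do not charge pluripolar sets. A positive current $S$ in a Kähler class $\alpha$ has $\int\langle S^n\rangle\le\alpha^n$. If $R$ has minimal singularities in a big and nef class $L$, then $\langle R^k\rangle$ represents $L^k$.

**(R2) Mixed inequality** (Kołodziej, Dinew [Di]). Let $\phi$ be bounded and psh, and let $\gamma$ be a constant Kähler form. If $(dd^c\phi)^n\ge g\gamma^n$ with $0\le g\in L^1$, then $dd^c\phi\wedge\gamma^{n-1}\ge g^{1/n}\gamma^n$.

**(R3) Envelopes.** Let $\chi$ be Kähler and let $u$ be $\chi$-psh. Put
$$v=\big(\sup\{w\in\operatorname{PSH}(X,\chi): w\le0,\ w\le u+O(1)\}\big)^*,\qquad \Gamma=\{v=0\}.$$
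By [DDL, §2 and Theorem 3.8],
$$\int\langle\chi_v^k\rangle\wedge\omega^{n-k}=\int\langle\chi_u^k\rangle\wedge\omega^{n-k},\qquad \langle\chi_v^n\rangle\le\mathbf 1_\Gamma\chi^n .$$
By [DT], $\mathbf 1_\Gamma\langle(\chi_v+s\omega)^n\rangle=\mathbf 1_\Gamma(\chi+s\omega)^n$ for all $s\ge0$. Comparing coefficients gives
$$\mathbf 1_\Gamma\langle\chi_v^k\rangle\wedge\omega^{n-k}=\mathbf 1_\Gamma\,\chi^k\wedge\omega^{n-k}.$$

**(R4) $L^2$ theory** (Hörmander, Skoda, Nadel, Demailly; see [De]). Let $\Phi$ be psh on a ball and let $f$ be a $\bar\partial$-closed $(0,1)$-form. One can solve $\bar\partial s=f$ with
$$\int|s|^2e^{-\Phi}\le C\int|f|^2e^{-\Phi},$$
where $C$ depends only on the ball. If $\Phi$ is smooth and strictly psh, the right side can be replaced by $\int|f|^2_{dd^c\Phi}e^{-\Phi}$.

The diagonal Bergman kernel of the weight $e^{-\Phi}$ is smooth. It is locally comparable to $\sum|g_i|^2$, where the $g_i$ generate the nonzero coherent ideal $\mathcal I(\Phi)=\{g:|g|^2e^{-\Phi}\in L^1_{\rm loc}\}$. This ideal is trivial wherever $\Phi$ has Lelong number zero.

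**(R5) Parabolic regularity** (complex Evans–Krylov theory [Chu] and Schauder estimates). Consider $\dot\varphi=-G(x,\theta_\varphi)$, with $G$ smooth, and convex with negative definite derivative in the form variable. Bounds on $|\varphi|$ and $C^{-1}\omega\le\theta_\varphi\le C\omega$ on a parabolic cylinder give interior bounds on all derivatives.

We also use Demailly's regularized maximum $M_\eta$. It is smooth, convex and nondecreasing, commutes with adding constants, and has bounded derivatives of each positive order. It lies between $\max$ and $\max+\eta$, and ignores entries more than $2\eta$ below the largest. In particular, $\theta+dd^cM_\eta(w_1,\dots,w_l)$ dominates a pointwise convex combination of the forms $\theta_{w_j}$.

## 3. Subsolutions

Let $A$ be a positive $(1,1)$-form with eigenvalues $\lambda_1\le\dots\le\lambda_n$ relative to $\omega$. Put
$$F(A)=\operatorname{tr}_A\omega=\sum_{i=1}^n\frac1{\lambda_i},\qquad P(A)=\sum_{i=1}^{n-1}\frac1{\lambda_i}.$$
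For $\omega$-orthonormal covectors $\xi_i$,
$$F(A)=\sum_{i=1}^n|\xi_i|_A^2,\qquad P(A)=\max_{(\xi_i)}\sum_{i=1}^{n-1}|\xi_i|^2_A. \tag{2}$$
We also need the operators
$$G(A)=\sum_{k=1}^nc_k\,\sigma_k(\lambda_1^{-1},\dots,\lambda_n^{-1})=\sum_{k=1}^n\binom nk c_k\frac{A^{n-k}\wedge\omega^k}{A^n}. \tag{3}$$
Here $c_1>0$ and $c_2,\dots,c_{n-1}\ge0$ are constants, and $c_n$ is either zero or a smooth positive function. The operator $F$ is a special case. Since $(\sigma_n/\sigma_{n-k})^{1/k}$ is concave, each nonzero summand is log-convex in $A$. Hence so is $G$.

Let $Q$ denote $P$ or $G$, extended by $+\infty$ to degenerate semipositive forms. It is continuous, convex and nonincreasing. A closed positive $(1,1)$-current $S$ is a **$Q$-subsolution of level $c$** if $Q(S_{ac})\le c$ almost everywhere. For $Q=F$ or $P$, this forces $S\ge\omega/c$.

In a chart, a subscript $r$ denotes convolution with a radial mollifier of radius $r$. Then $S_r\to S_{ac}$ almost everywhere. For $|x-y|\le r$ we have $Q(x,A)\le(1+\epsilon_r)Q(y,A)$, where $\epsilon_r\to0$ uniformly in $A$ and locally uniformly in $x$. Monotonicity and Jensen's inequality give
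$$Q(S_r)\le(1+\epsilon_r)\,\big(Q(S_{ac})\big)_r. \tag{4}$$
For constant coefficients, $\epsilon_r=0$.

**Lemma 1.** *(a) Suppose $S_j\to S$ weakly, $Q(S_{j,ac})\le g_j$, and $g_j\to g$ as distributions, with $g_j,g\in L^1_{\rm loc}$. Then $Q(S_{ac})\le g$ a.e.*

*(b) The maximum of two local potentials of $Q$-subsolutions of level $c$ is again such a potential.*

*Proof.* (a) Apply (4) to $S_j$. Let $j\to\infty$ and then $r\to0$.

(b) By (4) and convexity, $dd^cM_r(\phi_{1,r},\phi_{2,r})$ is a subsolution of level $(1+\epsilon_r)c$. Apply (a). ∎

**Lemma 2.** *Let $S$ be a closed positive $(1,1)$-current.*

*(a) The absolutely continuous part of $\langle S^k\rangle\wedge\omega^{n-k}$ is $S_{ac}^k\wedge\omega^{n-k}$.*

*(b) If $S$ is an $F$-subsolution of level $c$ with locally bounded potentials, then $(cS^q-qS^{q-1}\wedge\omega)\wedge[V]\ge0$ for every irreducible $V$ of dimension $1\le q\le n$.*

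*(c) Every $F$-subsolution of level $c$ satisfies $n\langle S^{n-1}\rangle\wedge\omega\le c\langle S^n\rangle$.*

*Proof.* Write locally $S=dd^c\phi$.

(a) Replacing $S$ by $S+s\omega$ and comparing coefficients reduces the claim to $k=n$. Since $\phi_r\ge\phi$,
$$(dd^c\max(\phi_r,-j))^n\ge\mathbf 1_{\{\phi>-j\}}(dd^c\phi_r)^n .$$
Let $r\to0$, using (R1) and Fatou's lemma. Restrict to $\{\phi>-j\}$ and let $j\to\infty$. This gives $\langle S^n\rangle\ge S_{ac}^n$.

Conversely, let $g\,dx$ be the absolutely continuous part of $\langle S^n\rangle$, where $dx$ is Lebesgue measure. For every constant $\gamma>0$ with $\gamma^n=dx$, (R2) gives
$$dd^c\max(\phi,-j)\wedge\gamma^{n-1}\ge\mathbf 1_{\{\phi>-j\}}g^{1/n}dx .$$
Let $j\to\infty$ and take absolutely continuous parts. Taking the infimum over a countable dense set of $\gamma$ yields $S_{ac}^n\ge g\,dx$.

(b) For smooth $S$, this says $\operatorname{tr}_{S|_V}(\omega|_V)\le c$, which holds because restriction decreases the trace. The general case follows from (4) and (R1).

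(c) Choose a smooth local strictly psh function $h$ with $F(dd^ch)\le c$. By Lemma 1(b), the local statement (b) with $q=n$ applies to $\max(\phi,h-j)$. Restrict to the plurifine open set $\{\phi>h-j\}$ and let $j\to\infty$. ∎

## 4. The flow selects a constant

Let $G$ be as in (3) and let $\theta$ be any Kähler form. Consider
$$\dot\varphi=-G(\chi_t),\qquad\chi_t=\theta+dd^c\varphi_t,\qquad\varphi_0=0. \tag{5}$$
For $G=F$ this is the J-flow, whose long-time existence is due to X. X. Chen.

Let $\mathcal Lh=-DG(\chi_t)[dd^ch]$. In an $\omega$-unitary frame diagonalizing $\chi_t$,
$$\mathcal Lh=\sum_i G_ih_{i\bar i},\qquad G_i=-\frac{\partial G}{\partial\lambda_i},\qquad \frac{c_1}{\lambda_i^2}\le G_i\le \frac G{\lambda_i}.$$

**Proposition 3.** *The flow (5) exists for all time, and*
$$(\partial_t-\mathcal L)\log\operatorname{tr}_\omega\chi_t\le C_0 \tag{6}$$
*with $C_0>0$ independent of $t$. There is a constant $c=c(G,\theta)>0$ such that, as $t\to\infty$,*
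$$\min_XG(\chi_t)\to c,\qquad G(\chi_t)\to c\ \text{ in }L^1(dV).$$
*Every weak limit point of $\chi_t$ is a $G$-subsolution of level $c$.*

*Proof.* **Long-time existence.** We have $(\partial_t-\mathcal L)\dot\varphi=0$, so
$$\min G(\theta)\le G(\chi_t)\le M:=\max G(\theta).$$
Thus $\chi_t\ge(c_1/M)\omega$, and the $G_i$ are uniformly bounded.

Use $\omega$-normal coordinates diagonalizing $\chi=\chi_t$ at a point. Each nonzero term $c_k\sigma_k$ in (3) is the squared norm of the identity map of $\Lambda^kT_X$, where the source has the metric induced by $\chi$ and the target has $c_k$ times the metric induced by $\omega$. A holomorphic section $s$ of a Hermitian bundle with curvature $\Theta$ satisfies $\partial_p\partial_{\bar p}|s|^2\ge-\langle\Theta_{p\bar p}s,s\rangle$. Summing over $k$ gives
$$\partial_p\partial_{\bar p}\,G(\chi)\ge\sum_iG_iR^\chi_{i\bar ip\bar p}-C,\qquad R^\chi_{i\bar ip\bar p}=-\partial_p\partial_{\bar p}\chi_{i\bar i}+\sum_j\frac{|\partial_p\chi_{i\bar j}|^2}{\lambda_j}.$$
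Put $\Lambda=\operatorname{tr}_\omega\chi$, so that $\partial_t\Lambda=-\sum_p\partial_p\partial_{\bar p}G(\chi)$. Since $\chi$ is closed, the fourth-order terms cancel in
$$(\partial_t-\mathcal L)\Lambda\le C\Lambda-\sum_{i,j,p}G_i\frac{|\partial_p\chi_{i\bar j}|^2}{\lambda_j}.$$
By Cauchy–Schwarz,
$$|\partial_i\Lambda|^2=\Big|\sum_j\partial_j\chi_{i\bar j}\Big|^2\le\Lambda\sum_j\frac{|\partial_j\chi_{i\bar j}|^2}{\lambda_j}.$$
These two inequalities give (6). Hence $\Lambda\le Ce^{C_0t}$, and (R5) gives existence for all time.

**Semiconcavity in time.** Put $w=\ddot\varphi=-DG[\dot\chi]$. Log-convexity of $G$ gives
$$(\partial_t-\mathcal L)w=-D^2G[\dot\chi,\dot\chi]\le-\frac{w^2}{G}\le-\frac{w^2}M .$$
By the maximum principle,
$$\ddot\varphi\le M/t. \tag{7}$$

**The constant.** Let $s(t)=\max_X\varphi_t$. The comparison principle gives $\varphi_{t+h}\le\varphi_t+s(h)$. So $s$ is subadditive, and $s(t)/t\to-c$ for some $c\in[\min G(\theta),M]$.

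Fix $0<\eta<1$. Using (7) on $[(1-\eta)t,t]$,
$$\dot\varphi_t\le\frac{\varphi_t-\varphi_{(1-\eta)t}}{\eta t}+M\log\frac1{1-\eta}\le\frac{s(\eta t)}{\eta t}+M\log\frac1{1-\eta}.$$
Letting $t\to\infty$ and then $\eta\to0$ gives $\liminf_t\min_XG(\chi_t)\ge c$.

The mean $\bar\varphi(t)=\int\varphi_t\,dV$ equals $s(t)+O(1)$, because $\varphi_t$ is $\theta$-psh. Using (7) on $[t,(1+\eta)t]$,
$$-\int G(\chi_t)\,dV=\bar\varphi'(t)\ge\frac{\bar\varphi((1+\eta)t)-\bar\varphi(t)}{\eta t}-M\eta\ \longrightarrow\ -c-M\eta .$$
Thus $\limsup_t\int G(\chi_t)\,dV\le c$. The minimum and the mean therefore both tend to $c$, which gives $L^1$ convergence. The last assertion is Lemma 1(a). ∎

## 5. Existence and uniqueness

**Lemma 4.** *Every closed positive current $S\in[\theta]$ satisfies*
$$c(G,\theta)\int\langle S^n\rangle\le\sum_{k=1}^n\binom nk\int c_k\langle S^{n-k}\rangle\wedge\omega^k .$$
*The same holds with $\min_XG(\chi)$ in place of $c(G,\theta)$, for any Kähler form $\chi\in[\theta]$.*

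*Proof.* Write $S=\chi_u$ and take $v,\Gamma$ from (R3). Replacing $S$ by $\chi_v$ changes none of the integrals, since the only nonconstant coefficient, $c_n$, multiplies $\omega^n$. After this replacement, restrict the measures on the right to $\Gamma$. By (R3), the right side is at least
$$\int_\Gamma G(\chi)\chi^n\ge\min_XG(\chi)\int\langle\chi_v^n\rangle .$$
This proves the second assertion. For the first, take $\chi=\chi_t$ and let $t\to\infty$. ∎

From now on, $\theta\in\alpha$ is an arbitrary Kähler form, $\chi_t$ is the J-flow starting at $\theta$, and $\zeta=c(F,\theta)$. Lemma 4 says that
$$\zeta\int\langle S^n\rangle\le n\int\langle S^{n-1}\rangle\wedge\omega\qquad\text{for all closed positive }S\in\alpha. \tag{8}$$

**Proposition 5.** *There is exactly one $F$-subsolution $T\in\alpha$ of level $\zeta$. It is the unique Kähler current in $\alpha$ with*
$$n\langle T^{n-1}\rangle\wedge\omega=\zeta\langle T^n\rangle. \tag{9}$$
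*Moreover, $\chi_t\to T$ weakly.*

*Proof.* A subsolution exists by Proposition 3 and weak compactness.

For any subsolution $S\in\alpha$ of level $\zeta$, the measure $\zeta\langle S^n\rangle-n\langle S^{n-1}\rangle\wedge\omega$ is nonnegative by Lemma 2(c). Its mass is nonpositive by (8). So $S$ solves (9). Conversely, Lemma 2(a) shows that a Kähler current $S$ solving (9) has $F(S_{ac})=\zeta$ a.e. In particular,
$$\text{every $F$-subsolution $S\in\alpha$ of level $\zeta$ has }F(S_{ac})=\zeta\text{ a.e.} \tag{10}$$

Let $\theta_{u_1},\theta_{u_2}$ be two such subsolutions. Put $w=\log(e^{u_1}+e^{u_2})$, $p=e^{u_1-w}$ and $h=u_1-u_2\in W^{1,1}(X)$. Then $w$ is $\theta$-psh, and almost everywhere
$$(\theta_w)_{ac}\ge p\,(\theta_{u_1})_{ac}+(1-p)(\theta_{u_2})_{ac}+p(1-p)\,i\partial h\wedge\bar\partial h .$$
Indeed, equality holds for smooth potentials, and the inequality follows by local mollification and Fatou's lemma.

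Since $F$ is convex and strictly decreasing, $F((\theta_w)_{ac})\le\zeta$, with strict inequality a.e. on $\{\partial h\ne0\}$. By (10), $\partial h=0$ a.e., so $h$ is constant. This proves uniqueness. All limit points of $\chi_t$ therefore equal $T$. ∎

## 6. Bergman approximation and the value of $\zeta$

**Lemma 6.** *Let $Q$ be $F$ or $P$, defined using a constant Kähler form on $\mathbb C^n$. Let $\phi$ be psh near a closed ball $\bar B$, with $Q((dd^c\phi)_{ac})\le c$. Let $K$ be the diagonal Bergman kernel of $B$ for the weight $e^{-m\phi}$, where $m>0$. Then*
$$Q\big(\tfrac1m dd^c\log K\big)\le c\quad\text{on }\{K>0\}.$$

*Proof.* First let $\phi$ be smooth. It is then strictly psh. Fix $x\in B$, and let $k=K(\cdot,x)/\sqrt{K(x)}$ be the normalized reproducing kernel. Complete $k$ to an orthonormal basis $k,e_1,e_2,\dots$. All $e_j$ vanish at $x$, so
$$\gamma:=dd^c\log K(x)=|k(x)|^{-2}\sum_j i\,de_j\wedge\overline{de_j}\,(x).$$
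Let $\ell$ be a complex affine function with $\ell(x)=0$. Expand $\ell k=\sum a_je_j$ and differentiate at $x$. Cauchy–Schwarz gives $i\,d\ell\wedge d\bar\ell\le\|\ell k\|^2\gamma$. Thus $\gamma>0$ and
$$|d\ell|^2_\gamma\le\|\ell k\|^2=\|\bar\ell k\|^2 .$$

For every holomorphic $f$ in the Bergman space, $\langle f,\bar\ell k\rangle=\langle\ell f,k\rangle=0$. Hence $\bar\ell k$ is the solution of $\bar\partial s=k\,d\bar\ell$ of minimal norm. The sharp estimate in (R4) now gives
$$|d\ell|^2_{\gamma/m}\le\int_B|d\ell|^2_{dd^c\phi}\;|k|^2e^{-m\phi}.$$
The density $|k|^2e^{-m\phi}$ has total mass one and does not depend on $\ell$. Sum over $n$, respectively $n-1$, orthonormal covectors $d\ell$. By (2), $Q(\gamma/m)\le c$.

In general, apply this to the mollifications $\phi_r\downarrow\phi$, which satisfy the hypothesis by (4). Their kernels decrease to a limit that is at least $K$. By Montel's theorem and Fatou's lemma, their normalized extremal functions at $x$ subconverge to a function of norm at most one for the weight $e^{-m\phi}$. So the limit equals $K$. Lemma 1(a) finishes the proof. ∎

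Call a quasi-psh function $v$ **tame** if it has the following properties:

* Locally $v=b\log\sum|g_i|^2+O(1)$, where $b>0$ and the $g_i$ generate a fixed nonzero coherent ideal sheaf.
* Outside its pole set, $v$ is smooth and $|\nabla^jv|\le Ce^{-Nv}$ for $1\le j\le3$ and some $C,N$.

**Proposition 7.** *Let $Q$ be $F$ or $P$, and let $\theta_u$ be a $Q$-subsolution of level $c$. For each $c'>c$ there is a tame $v$ such that $\theta_v$ is a $Q$-subsolution of level $c'$. The poles of $v$ lie in the set where $u$ has positive Lelong number.*

*Proof.* Fix a small $\epsilon>0$. Choose finitely many coordinate balls $B_j''\Subset B_j'\Subset B_j$, with the $B_j''$ covering $X$. Arrange that, near $\bar B_j$, we have $\theta=dd^ch_j$ and $\omega_j\le\omega\le(1+\epsilon)\omega_j$ for a constant form $\omega_j$.

Let $K_j$ be the Bergman kernel of $B_j$ for the weight $e^{-m(h_j+u)}$, and put $w_j=\frac1m\log K_j-h_j$. By Lemma 6, $Q(\theta_{w_j})\le(1+\epsilon)c$ outside the zero set of $\mathcal I(mu)$.

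We claim that, with $C$ independent of $m$,
$$w_j\le w_l+C/m\quad\text{on }\overline{B'_j}\cap\overline{B'_l}. \tag{11}$$
Given $x$ in this set, take a ball $U\subset B_j\cap B_l$ centred at $x$, of uniform radius. Let $\kappa$ be a cutoff supported in $U$ and equal to $1$ on the half ball. Write $h_l-h_j=2\operatorname{Re}g$ on $U$, with $g$ holomorphic. Let $f$ be holomorphic on $B_j$, of unit norm, with $|f(x)|^2=K_j(x)$.

Use (R4) to solve $\bar\partial s=fe^{mg}\bar\partial\kappa$ on $B_l$, with $\Phi=m(h_l+u)+n\log|z-x|^2$. The singular weight forces $s(x)=0$. The holomorphic function $\kappa fe^{mg}-s$ has norm bounded independently of $m$ and $x$. Hence $K_l(x)\ge e^{-C}K_j(x)e^{m(h_l-h_j)(x)}$, which is (11).

Choose $\tau_j\in C_c^\infty(B_j',[0,1])$ equal to $1$ on $B_j''$. Since $\theta_{w_j}\ge\omega/((1+\epsilon)c)$, there is $\eta>0$, independent of $m$, such that
$$\theta+dd^c(w_j+4\eta\tau_j)\ge(1-\epsilon)\theta_{w_j}.$$
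Take $m$ with $C/m<\eta$. Outside the zero set of $\mathcal I(mu)$, put
$$v(x)=M_\eta\big(w_j(x)+4\eta\tau_j(x):\ x\in B_j'\big).$$
By (11), the $j$-th entry is ignored near $\partial B_j'$. So $v$ is smooth there, and convexity gives $Q(\theta_v)\le\frac{1+\epsilon}{1-\epsilon}c$.

On $B_j'$ we have $v=\frac1m\log K_j+O(1)$. Thus $v$ extends to a $\theta$-psh function, with the required singularities by (R4). The derivative bounds follow from the smoothness of the $K_j$ and the bounds on the derivatives of $M_\eta$. ∎

**Proof of Theorem A(1) and A(4).** We first show that $\zeta=\zeta_{\min}$.

Let $L=\pi^*\alpha-[D]$ be a test class, and let $R\in L$ have minimal singularities. Apply (8) to $S=\pi_*(R+[D])\in\alpha$. The currents $S$ and $R$ agree outside proper analytic sets, so (R1) gives $\zeta L^n\le nL^{n-1}\cdot\pi^*\beta$. Hence $\zeta\le\zeta_{\min}$.

Conversely, let $c'>\zeta$. Proposition 7, applied to $T$, gives a tame $v$ with $F(\theta_v)\le c'$ off its pole set $\Sigma$. Principalize its ideal by blow-ups with smooth centres, $\pi:Y\to X$. Then $\pi^*\theta_v=[D]+R$, where $D$ is effective and $R\ge\pi^*\omega/c'$ has locally bounded potentials. The class $L$ of $R$ is therefore nef and big, and
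$$nL^{n-1}\cdot\pi^*\beta=\int_{X\setminus\Sigma}n\,\theta_v^{n-1}\wedge\omega\le c'\int_{X\setminus\Sigma}\theta_v^n=c'L^n .$$
So $\zeta_{\min}\le\zeta$. Proposition 5 now gives A(1), and shows that $T$ does not depend on $\theta$.

Lemma 4 with $S=T$ gives $\min_XF(\chi)\le\zeta$ for every Kähler form $\chi\in\alpha$. The flow approaches this bound. Finally, Lemma 2(c) and (8) show that every $F$-subsolution in $\alpha$ has level at least $\zeta$, and $T$ attains this level. This proves A(4). ∎

## 7. A strict barrier always exists

**Proposition 8.** *The class $\alpha$ contains a $P$-subsolution of level strictly less than $\zeta$.*

*Proof.* Fix $a>0$ with $a\zeta<1$ and $\theta-a\omega>0$. Put $b_k=a^{k-1}(k-a\zeta)>0$ for $1\le k\le n$. Expanding $\prod(1+ay_i)$ and its derivative in $a$ gives
$$\prod_{i=1}^n(1+ay_i)\Big(\zeta-\sum_{i=1}^n\frac{y_i}{1+ay_i}\Big)=\zeta-\sum_{k=1}^nb_k\sigma_k(y). \tag{12}$$
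The current $R_0=T-a\omega$ is a Kähler current, so $\int\langle R_0^n\rangle>0$. By multilinearity, (9) becomes
$$\zeta\langle R_0^n\rangle=\sum_{k=1}^n\binom nkb_k\langle R_0^{n-k}\rangle\wedge\omega^k. \tag{13}$$
The last term is a positive volume form. We will redistribute its mass arbitrarily.

**Step 1: a uniform gain on average.** Let $f>0$ be smooth with $\int f\,dV=1$. Let $G_f$ be the operator (3) with coefficients $b_1,\dots,b_{n-1},b_nf$. Lemma 4 applied to $R_0$, together with (13), gives $c(G_f,\theta-a\omega)\le\zeta$. By Proposition 3, there is a closed positive current $R\in\alpha-a\beta$ with $G_f(R_{ac})\le\zeta$ a.e.

Put $S=R+a\omega\in\alpha$. Let $y_1\ge\dots\ge y_n$ be the reciprocals of the eigenvalues of $R_{ac}$. Then $P(S_{ac})=\sum_{i<n}y_i/(1+ay_i)$. Identity (12) at $(y_1,\dots,y_{n-1},0)$ gives
$$\prod_{i<n}(1+ay_i)\,\big(\zeta-P(S_{ac})\big)\ge\zeta-\sum_{k<n}b_k\sigma_k(y)\ge b_nf\sigma_n(y).$$
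Since $b_1y_i\le\zeta$, we have $1+ay_i\le1/b_1$. Therefore
$$P(S_{ac})\le\zeta-b_1^{n-1}b_n\,f\sigma_n(y).$$

By Lemma 2(a) and (R1),
$$\int\sigma_n(y)^{-1}dV=\frac1{\beta^n}\int R_{ac}^n\le\frac{(\alpha-a\beta)^n}{\beta^n}.$$
Cauchy–Schwarz gives $1\le\int f^2\sigma_n(y)\,dV\cdot\int\sigma_n(y)^{-1}dV$. Hence
$$\int P(S_{ac})f\,dV\le\zeta-\delta_0,\qquad\delta_0:=\frac{b_1^{n-1}b_n\,\beta^n}{(\alpha-a\beta)^n}>0. \tag{14}$$
The constant $\delta_0$ does not depend on $f$.

**Step 2: minimax.** Let $\mathcal K$ be the set of $P$-subsolutions of level $\zeta$ in $\alpha$. It is convex, and it is weakly compact by Lemma 1(a). It contains the currents $S$ from Step 1.

The function $J(S,f)=\int P(S_{ac})f\,dV$ is affine in $f$ and convex in $S\in\mathcal K$. It is also lower semicontinuous in $S$. Indeed, if $S_j\to S$, Lemma 1(a) shows that every weak-$*$ limit of the bounded sequence $P(S_{j,ac})$ dominates $P(S_{ac})$.

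These are the hypotheses of the Kneser–Fan minimax theorem. With (14), it gives
$$\min_{S\in\mathcal K}\sup_fJ(S,f)=\sup_f\min_{S\in\mathcal K}J(S,f)\le\zeta-\delta_0 .$$
A minimizer satisfies $P(S_{ac})\le\zeta-\delta_0$ a.e. ∎

A **barrier** is a tame $\theta$-psh function $\psi$ such that $\theta_\psi$ is a $P$-subsolution of some level less than $\zeta$. Barriers exist by Propositions 7 and 8. Define
$$Z=\bigcap_{\psi\text{ a barrier}}\{\psi=-\infty\}.$$
This is a proper analytic set depending only on $(\alpha,\omega)$. Proposition 7 gives the following criterion.

**(∗)** *If a $P$-subsolution in $\alpha$ of level less than $\zeta$ has a potential bounded near $x$, then $x\notin Z$.*

By the Noetherian property, finitely many barriers suffice to cut out $Z$. Applying Proposition 7 to their maximum gives a barrier whose pole set is exactly $Z$.

## 8. Smooth convergence outside $Z$

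**Proof of Theorem A(2) and A(3).** Let $\psi\le0$ be any barrier, with $P(\theta_\psi)\le\zeta-3\delta$ for some $\delta>0$. Put $u_t=\varphi_t-\int\varphi_t\,dV$. These functions are uniformly bounded above and uniformly bounded in $L^1$. By Proposition 3, there is $t_0$ such that $F(\chi_t)\ge\zeta-\delta$ on $X$ for all $t\ge t_0$.

**Step 1: the lower bound.** We claim that
$$u_t\ge\psi-C\qquad(t\ge t_0). \tag{15}$$
The function $w=u_t-\psi$ tends to $+\infty$ at the poles of $\psi$. Take a coordinate unit ball, with uniformly controlled geometry, centred at a minimum point of $w$. Since $\theta_\psi\ge\omega/\zeta$, there is a uniform $\epsilon>0$ such that
$$B:=\theta_\psi-\epsilon\,dd^c|z|^2>0,\qquad P(B)\le\zeta-2\delta .$$
Put $w_\epsilon=w+\epsilon|z|^2$. For every real linear function $l$ of norm at most $\epsilon/2$, the function $w_\epsilon-l$ attains its minimum over the closed ball at interior points away from the poles. Let $\Gamma$ be the set of all these points.

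On $\Gamma$ we have $D^2w_\epsilon\ge0$, so $\chi_t\ge B$. Hence
$$\frac1{\lambda_n(\chi_t)}=F(\chi_t)-P(\chi_t)\ge\delta .$$
Thus $dd^cw_\epsilon=\chi_t-B\le\omega/\delta$ on $\Gamma$. There the nonnegative matrix $D^2w_\epsilon$ has bounded trace, and so bounded determinant.

The image $Dw_\epsilon(\Gamma)$ contains a ball of radius $\epsilon/2$. By the area formula, the measure of $\Gamma$ has a uniform positive lower bound. On $\Gamma$ we also have $u_t\le w\le\min w+\epsilon/2$. The $L^1$ bound on $u_t$ therefore bounds $\min w$ from below. This proves (15).

**Step 2: the second-order bound.** In an $\omega$-unitary frame diagonalizing $\chi_t$, let $p_i=(\theta_\psi)_{i\bar i}$. Since $1/p_i\le(\theta_\psi^{-1})_{i\bar i}$, formula (2) gives $\sum_{i<n}1/p_i\le P(\theta_\psi)$. Therefore, for $t\ge t_0$,
$$
\begin{aligned}
(\partial_t-\mathcal L)(u_t-\psi)&=\int F(\chi_t)\,dV+\sum_i\Big(\frac{p_i}{\lambda_i^2}-\frac2{\lambda_i}\Big)\\
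&\ge\zeta-\delta-\sum_{i<n}\frac1{p_i}-\frac2{\lambda_n}\ \ge\ 2\delta-\frac2{\lambda_n}.
\end{aligned}
$$
Let $A=C_0/\delta$, with $C_0$ from (6), and put
$$H=\log\operatorname{tr}_\omega\chi_t-A(u_t-\psi).$$
On $X\times[t_0,t_1]$, the maximum of $H$ is attained away from the poles. If it occurs at a time $t>t_0$, then
$$0\le C_0-A(2\delta-2/\lambda_n),$$
so $\lambda_n\le2/\delta$ at that point. By (15), $H$ is bounded above independently of $t_1$. Thus
$$C^{-1}\omega\le\chi_t\le Ce^{-A\psi}\omega\qquad(t\ge t_0).$$

**Step 3: conclusion.** Take $\psi$ with pole set $Z$. Apply (R5) to $\varphi_t-\bar\varphi(t_1)$ for $t\in[t_1-1,t_1+1]$. This bounds all derivatives of $\chi_t$ on compact subsets of $X\setminus Z$, uniformly in time. Since $\chi_t\to T$ weakly, the convergence is smooth there, and $T$ is a Kähler metric on $X\setminus Z$. ∎

## 9. Proof of Theorem B

We use the theorem of G. Chen and Song [Ch, So]: if $\mu_V<\mu$ for every proper positive-dimensional $V$, then the J-equation has a smooth solution for every Kähler form in $\beta$.

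### Lelong numbers

Suppose that all Lelong numbers of $T$ vanish. Proposition 7 gives smooth Kähler forms in $\alpha$ with $F\le\zeta+\epsilon\le\mu+\epsilon$. Integrating Lemma 2(b) and letting $\epsilon\to0$ gives semistability.

Assume from now on that the pair is semistable. Replacing $\beta$ by $\beta+\epsilon\alpha$ increases $\mu_V$ by $\epsilon\dim V$. The Chen–Song theorem therefore gives smooth functions $\phi_\epsilon$, with $\theta_{\phi_\epsilon}>0$, such that
$$\operatorname{tr}_{\theta_{\phi_\epsilon}}(\omega+\epsilon\theta)=\mu+n\epsilon .$$
Since $\theta\le C\omega$,
$$\frac{\mu}{1+C\epsilon}\le F(\theta_{\phi_\epsilon})\le\mu+n\epsilon .$$
By A(4), $\zeta=\mu$, as was proved in [Fu].

Fix a barrier $\psi\le0$ with pole set $Z$. Given $0<s<1$, convexity of $P$ shows that
$$\psi_s=s\psi+(1-s)\phi_{\epsilon(s)} \tag{16}$$
is a barrier when $\epsilon(s)$ is small enough. Write $T=\theta_u$. Passing to the limit in (15) gives $u\ge s\psi-C_s$ for every $s$. So all Lelong numbers of $T$ vanish.

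We already know that $\operatorname{sing\,supp}T\subset Z$. Two inclusions remain.

### The inclusion $\operatorname{Dest}^{opt}\subset\operatorname{sing\,supp}T$

Let $V$ be irreducible of dimension $1\le q<n$, and suppose that $T$ is smooth near a point $x\in V$. For large $C_\epsilon$, the current $\theta+dd^c\max(u,\phi_\epsilon-C_\epsilon)$ equals $T$ on a fixed small neighbourhood $U$ of $x$. It is an $F$-subsolution of level $\mu+n\epsilon$ with bounded potential. By Lemma 2(b),
$$\big((\mu+n\epsilon)\alpha^q-q\alpha^{q-1}\beta\big)\cdot V\ge\int_{V\cap U}\big(\mu T^q-qT^{q-1}\wedge\omega\big).$$
The right side is independent of $\epsilon$. It is positive because $\operatorname{tr}_{T|_V}(\omega|_V)<\operatorname{tr}_T\omega=\mu$ on $V_{\rm reg}\cap U$. Hence $\mu_V<\mu$, which proves the inclusion.

### The inclusion $Z\subset\operatorname{Dest}^{opt}$

The set $Z$ has no isolated points. Near such a point we could replace $\psi$ by $\max(\psi,A|z|^2-C)$, with $A$ and then $C$ large, contradicting (∗).

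Let $V$ be an irreducible component of $Z$, and suppose that $\mu_V<\mu$. We will contradict (∗) at a general point of $V$.

**Step 1: a subsolution on $V$.** Let $\pi:Y\to X$ be a composition of blow-ups with smooth centres over $V_{\rm sing}$, such that the strict transform $\widetilde V$ is smooth. Let $E$ be the exceptional divisor. Write $\pi^{-1}(Z)=\widetilde V\cup Z'$, where $Z'\supset E$ is analytic and does not contain $\widetilde V$.

There are Kähler forms $\theta',\omega'$ on $Y$, with classes arbitrarily close to $\pi^*\alpha,\pi^*\beta$, such that
$$\omega'\ge\pi^*\omega,\qquad\theta'=\pi^*\theta+dd^ch\ \text{ on }Y\setminus E,$$
where $h\le0$ is smooth on $Y\setminus E$. Here $[\theta']$ is $\pi^*\alpha$ minus a small effective exceptional divisor. Choose the forms so that the slope of $\widetilde V$ for $([\theta'],[\omega'])$ is less than $\mu$.

Apply Theorem A and Proposition 7 on $\widetilde V$. Since the minimal slope is at most the slope, we obtain a tame $v\le0$ on $\widetilde V$ such that, off its poles,
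$$\gamma:=\theta'|_{\widetilde V}+dd^cv>0,\qquad \operatorname{tr}_\gamma(\omega'|_{\widetilde V})\le c<\mu .$$
If $\dim V=1$, simply take $\gamma$ proportional to $\omega'|_{\widetilde V}$.

By [DP, Lemma 2.1], there is a quasi-psh function $\ell\le0$ on $Y$ such that $e^\ell$ is smooth and vanishes exactly on $Z'$. Add a small positive multiple of $\ell|_{\widetilde V}$ to $v$, and increase $c<\mu$ slightly. The pole set $W\subsetneq\widetilde V$ of $v$ is now an analytic set containing $\widetilde V\cap Z'$, and $e^v$ is continuous. For some $N$, on $\widetilde V\setminus W$,
$$|\nabla^jv|\le Ce^{-Nv}\quad(1\le j\le3),\qquad\operatorname{dist}(\cdot,Z')\ge C^{-1}e^{Nv}. \tag{17}$$

**Step 2: extension to a pinched neighbourhood.** On an $\omega'$-tubular neighbourhood of $\widetilde V$, let $\rho$ be the distance to $\widetilde V$. Let $\bar v$ be the extension of $v$ that is constant along normal geodesics. Put
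$$\hat v=\bar v+Ae^{-2N\bar v}\rho^2 .$$
At points of $\widetilde V\setminus W$,
$$\theta'_{\hat v}=\theta'_{\bar v}+Ae^{-2Nv}\,dd^c\rho^2 .$$
The first term has tangential block $\gamma\ge\omega'|_{\widetilde V}/c$, and all its entries are $O(e^{-Nv})$. The form $dd^c\rho^2$ is a fixed positive multiple of the normal part $\omega'_\perp$ of $\omega'$. Given $\eta>0$, Cauchy–Schwarz shows that for $A$ large,
$$\theta'_{\hat v}\ge(1-\eta)\gamma\oplus\eta^{-1}\omega'_\perp\quad\text{along }\widetilde V\setminus W .$$
Choose $\eta$ so that $c':=c/(1-\eta)+n\eta<\mu$. Then $\operatorname{tr}_{\theta'_{\hat v}}\omega'\le c'$ along $\widetilde V\setminus W$. In particular, $\theta'_{\hat v}\ge\omega'/c'$ there.

By (17), $|\nabla\theta'_{\hat v}|\le Ce^{-N_1\bar v}$ for some $N_1\ge N$. For small $\delta>0$, consider the open set
$$\Omega=\{\rho<\delta e^{N_1\bar v}\}\supset\widetilde V\setminus W .$$
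Along a normal geodesic in $\Omega$, the form $\theta'_{\hat v}$ differs by at most $C\delta$ from the parallel transport of its initial value. Hence, for $\delta$ small,
$$\theta'_{\hat v}>0,\qquad \operatorname{tr}_{\theta'_{\hat v}}\omega'\le c''<\mu\quad\text{on }\Omega. \tag{18}$$
After shrinking $\delta$, (17) also gives $\operatorname{dist}(\cdot,Z')>\rho$ and $\hat v\le\bar v+1$ on $\overline\Omega\setminus W$. In particular, $\pi$ embeds $\Omega$ in $X$.

**Step 3: gluing.** On $\partial\Omega\setminus W$, the distance to $\pi^{-1}(Z)$ equals $\rho=\delta e^{N_1\bar v}>0$. The function $\pi^*\psi$ has analytic singularities along $\pi^{-1}(Z)$. The Łojasiewicz inequality therefore gives
$$\pi^*\psi\ge C_1\bar v-C_1\quad\text{on }\partial\Omega\setminus W$$
for some $C_1>1$. Take $s=1/C_1$ in (16). For $C_2$ large,
$$\pi^*\psi_s\ge\hat v+h-C_2+1\quad\text{on }\partial\Omega\setminus W .$$
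Define
$$\Psi=\begin{cases}\max(\pi^*\psi_s,\ \hat v+h-C_2)&\text{on }\Omega,\\ \pi^*\psi_s&\text{on }Y\setminus(\Omega\cup W).\end{cases}$$
Near each point of $\partial\Omega\setminus W$ both entries are continuous, so $\Psi=\pi^*\psi_s$ there. Thus $\Psi$ is $\pi^*\theta$-psh on $Y\setminus W$. It is bounded above, so it extends across $W$ and descends to a $\theta$-psh function on $X$.

By (18), the inequalities $P\le F$ and $\pi^*\omega\le\omega'$, and Lemma 1(b), this function defines a $P$-subsolution of level less than $\mu=\zeta$. It is bounded near every point of the nonempty set $\pi(\widetilde V\setminus W)\subset Z$. This contradicts (∗).

Every irreducible component $V$ of $Z$ therefore has positive dimension and satisfies $\mu_V=\mu$. Hence $Z\subset\operatorname{Dest}^{opt}(\alpha,\beta)$, and Theorem B is proved. ∎
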